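\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FK}{\mathcal{E}}
\newcommand{\Ni}{\mathfrak{B}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\BarC}{\mathrm{Bar}}
\newcommand{\sgn}{\operatorname{sgn}}
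\newcommand{\sref}[1]{\S\ref{#1}}

\title{Fomin-Kirillov algebras and Hurwitz cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fomin-Kirillov algebra $\FK_n$ is the quadratic cover of a Nichols algebra $\Ni_n$ attached to the rack of transpositions in $S_n$. A conjecture going back to Milinski--Schneider and Majid asserts that the two algebras coincide. This article disproves the conjecture for all $n \ge 11$, over every field: there are further relations in degree $39$. More generally, for any finite rack we show that the periods of a canonical form on a compactified Hurwitz space are the coefficients of a minimal relation of the Nichols algebra. The proof uses a cochain homotopy that moves such a form into the subcomplex of cochains that respect behavioural equivalence of words. For transpositions the required form comes from the curves of genus $10$ that lie on a K3 surface.
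\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:Intro}

\subsection{Motivation and background}

Fomin and Kirillov \cite{FK} introduced the algebra $\FK_n$ as a combinatorial model for Schubert calculus. It has generators $x_{ij} = -x_{ji}$, where $1 \le i \ne j \le n$, and relations
\begin{equation}\label{eq:FK}
x_{ij}^2 = 0, \qquad x_{ij}x_{kl} = x_{kl}x_{ij}, \qquad
x_{ij}x_{jk} + x_{jk}x_{ki} + x_{ki}x_{ij} = 0
\end{equation}
for distinct indices $i,j,k,l$. It contains the cohomology ring of the flag manifold as a commutative subalgebra.

Fomin--Procesi \cite{FoP} and Milinski--Schneider \cite{MS} showed that $\FK_n$ is a braided Hopf algebra. Its generators span a space $V_n$ with the Yang-Baxter operator
\begin{equation}\label{eq:Braiding}
x_{ij} \otimes x_{kl} \mapsto x_{kl} \otimes x_{\tau(i)\tau(j)}, \qquad \tau = (k\,l),
\end{equation}
and \eqref{eq:FK} are precisely the quadratic relations of the associated Nichols algebra $\Ni_n$. We thus have a surjection $\FK_n \to \Ni_n$. In characteristic zero it is bijective for $n \le 4$ by \cite{MS}, and for $n=5$ by a computation of Gra\~na, see \cite{GHV}.

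It has been conjectured to be bijective for all $n$, see Milinski--Schneider \cite{MS}, Majid \cite{Majid}, and Bazlov \cite{Bazlov}, who extended the Nichols model of Schubert calculus to all finite Coxeter groups. An equivalent formulation is that the natural bilinear form on $\FK_n$ is non-degenerate \cite{BLM}. The companion problem, that of dimension, has just been solved: $\FK_n$ is infinite-dimensional for $n \ge 6$ \cite{AAHLRV}. To our knowledge the comparison of $\FK_n$ with $\Ni_n$ had remained open for every $n \ge 6$.

\subsection{Relations of Nichols algebras}

We recall only what is needed to state the main result; details follow in \sref{sec:Definitions}.

\begin{notation}[Nichols algebras]
We work over $\C$ unless another field is named. Let $c$ be a Yang-Baxter operator on a finite-dimensional vector space $V$. The \emph{symmetrizer} $\Omega_m$ is the sum of the $m!$ positive permutation braids, acting on $V^{\otimes m}$ via $c$. The kernels $I_m = \ker \Omega_m$ form an ideal $I$ of the tensor algebra $T = T(V)$, and $\Ni = T/I$ is the \emph{Nichols algebra} of $c$. Its \emph{minimal relations} of degree $m$ form the space
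\[
R_m = I_m \big/ (V \otimes I_{m-1} + I_{m-1} \otimes V).
\]
Thus $\Ni$ is quadratic if and only if $R_m = 0$ for all $m \ge 3$.
\end{notation}

\begin{theorem}\label{thm:Main}
For every $n \ge 11$ the Nichols algebra $\Ni_n$ has minimal relations of degree $39$. More precisely, $\dim R_{39} \ge 55\binom{n}{11}$. Over every field, the surjection $\FK_n \to \Ni_n$ has a kernel of at least this dimension in degree $39$.
\end{theorem}

We make no claim about $6 \le n \le 10$, nor do we claim that $39$ is the first degree in which the two algebras differ.

\subsection{Hurwitz cohomology}

Theorem \ref{thm:Main} follows from a construction of relations that applies to all finite racks.

\begin{notation}[racks and Hurwitz spaces]
A \emph{rack} is a set $Q$ with an operation $(x,y) \mapsto x^y$ for which $c_Q \colon (x,y) \mapsto (y,x^y)$ is bijective and satisfies the braid relation. The braid group $\Br_m$ then acts on $Q^m$. For finite $Q$ we write $\Ni(Q)$ for the Nichols algebra of the operator $-c_Q$ on $V = \C Q$.

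Let $\Conf_m$ be the space of $m$-element subsets of $\C$ with sum zero. The \emph{Hurwitz space} $\Hur_m$ is its covering with fibre $Q^m$. Up to scaling it has dimension $m-2$. An $(m-2)$-form on $\Hur_m$ is \emph{of the first kind} if it comes from a holomorphic form on a smooth compactification of the quotient by scaling (Definition \ref{def:FirstKind}).

The real configurations $a_1 < \dots < a_m$, taken up to positive scaling, form an open simplex $\Sigma$ of dimension $m-2$. Each word $x \in Q^m$ determines a lift $\Sigma_x$ of this simplex to the Hurwitz space.
\end{notation}

\begin{theorem}\label{thm:Periods}
Let $Q$ be a finite rack and $m \ge 3$. For every form $\omega$ of the first kind on $\Hur_m$ the tensor
\[
w(\omega) = \sum_{x \in Q^m} \Bigl( \int_{\Sigma_x} \omega \Bigr) \, x_1 \otimes \dots \otimes x_m
\]
vanishes in $\Ni(Q)$. If $\omega \ne 0$, then this relation is not a consequence of relations of lower degree. In other words, $\omega \mapsto [w(\omega)]$ embeds the forms of the first kind into $R_m$.
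\end{theorem}

The plan of the proof has a parallel in Eisermann's deformation theory of $c_Q$ \cite{Eis}. He calls two elements of $Q$ \emph{behaviourally equivalent} if they act in the same way on every element. This notion singles out a small subcomplex of a large cochain complex built from braids, and an explicit homotopy moves every cocycle into the subcomplex.

We transfer his terminology from letters to words. Two linear combinations of words will be called behaviourally equivalent if they cannot be told apart by pulling out their strands one after another; this amounts to equality in $\Ni(Q)$. Our large complex computes $H^*(\Hur_m)$, the subcomplex that respects the equivalence computes $R_m$, and a homotopy moves $\omega$ into the subcomplex.

There are two differences. Our homotopy is geometric rather than combinatorial, and it is available only for certain cocycles (see Example \ref{exm:Trivial}). We also use it in the opposite direction: in \cite{Eis} the small complex bounds the cohomology of the large one, whereas here a known class of the large complex forces the small one to have cohomology.

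\begin{remark}
The link between symmetrizers and the homology of configuration spaces goes back to Schechtman--Varchenko \cite{SV}. Ellenberg--Tran--Westerland \cite{ETW} expressed the homology of Hurwitz spaces by quantum shuffle algebras, and our large complex is a version of theirs.

The closest earlier result is due to Kapranov--Schechtman \cite{KS}, who identified the bar complex of a Nichols algebra with a stalk of an intersection complex; see \cite{CER,Ma} for further developments. Their theorem offers another route to the non-vanishing of $R_m$. We do not use it, because the direct argument is elementary and gives the coefficients of the relation. The geometric input for Theorem \ref{thm:Main} is a divisor class computed by Farkas--Popa \cite{FP}, combined with a determinant considered by Logan \cite{Logan}.
\end{remark}

\subsection{How this article is organized}

Section \ref{sec:Definitions} collects the algebraic preliminaries and disposes of the signs in \eqref{eq:Braiding}. Section \ref{sec:Complex} describes the Hurwitz complex and its behavioural subcomplex. Section \ref{sec:Homotopy} constructs the homotopy and proves Theorem \ref{thm:Periods}. Section \ref{sec:GenusTen} produces a form of the first kind for transpositions and deduces Theorem \ref{thm:Main}. Examples are given in Section \ref{sec:Examples} and open questions in Section \ref{sec:Questions}.

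\section{Racks, Nichols algebras, and behavioural equivalence}\label{sec:Definitions}

\subsection{Symmetrizers}

A Yang-Baxter operator $c$ on $V$ defines operators $c_1,\dots,c_{m-1}$ on $V^{\otimes m}$ that satisfy the braid relations. For $\pi \in S_m$ with reduced expression $s_{i_1} \cdots s_{i_l}$ we put $c_\pi = c_{i_1} \cdots c_{i_l}$.

A composition $\alpha = (\alpha_1,\dots,\alpha_k)$ of $m$ cuts $\{1,\dots,m\}$ into $k$ consecutive non-empty \emph{blocks}. Let $S_\alpha \subset S_m$ be the subgroup that preserves each block, and set
\[
\Omega_\alpha = \sum_{\pi \in S_\alpha} c_\pi = \Omega_{\alpha_1} \otimes \dots \otimes \Omega_{\alpha_k}.
\]
Then $V^{\otimes m}/\ker\Omega_\alpha$ is the tensor product of the components of $\Ni$ of degrees $\alpha_1,\dots,\alpha_k$.

If $\beta$ refines $\alpha$, let $S_\alpha^\beta$ be the set of $\pi \in S_\alpha$ such that $\pi^{-1}$ is increasing on each block of $\beta$. Every element of $S_\alpha$ is uniquely a product $\sigma\pi$ with $\sigma \in S_\beta$ and $\pi \in S_\alpha^\beta$, and the lengths add. Hence
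\begin{equation}\label{eq:Factor}
\Omega_\alpha = \Omega_\beta \, \Delta_\alpha^\beta, \qquad\text{where}\quad
\Delta_\alpha^\beta = \sum_{\pi \in S_\alpha^\beta} c_\pi .
\end{equation}

\begin{remark}\label{rem:Additive}
We have $R_m = \ker\Omega_m / (\ker\Omega_{(1,m-1)} + \ker\Omega_{(m-1,1)})$. This expression makes sense for every $\Br_m$-module and respects direct sums. In particular, $R_m$ depends only on the $\Br_m$-module $V^{\otimes m}$. For $\Ni(Q)$, every $\Br_m$-stable subset $O \subset Q^m$ contributes a direct summand $R(O)$ of $R_m$, and disjoint subsets contribute independent summands.
\end{remark}

\subsection{Behavioural equivalence}

Let $Q$ be a finite rack and $c = -c_Q$. Then $c_\pi = \sgn(\pi)\,\tilde\pi$, where $\tilde\pi$ is the permutation of $Q^m$ given by the positive braid of $\pi$.

\begin{definition}
Two tensors $u,u' \in V^{\otimes m}$ are \emph{behaviourally equivalent} if $\Omega_m u = \Omega_m u'$.
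\end{definition}

\begin{remark}
For $y \in Q$ let $\partial_y$ pull out a strand of colour $y$ to the left:
\[
\partial_y (x_1 \cdots x_m) = \sum_{i \,:\, x_i = y} (-1)^{i-1} \, x_1^{y} \cdots x_{i-1}^{y} \, x_{i+1} \cdots x_m .
\]
This is the move that appears in the Yang-Baxter coboundary of \cite{Eis}. By \eqref{eq:Factor} and induction, the coefficient of $y_1 \cdots y_m$ in $\Omega_m u$ is $\partial_{y_m} \cdots \partial_{y_1} u$. Two tensors are thus equivalent exactly if all these tests give the same result.
\end{remark}

We equip $V^{\otimes m}$ with the bilinear form $\langle\,,\rangle$ for which the basis $Q^m$ is orthonormal.

\begin{lemma}\label{lem:Transpose}
The operator $\Omega_\alpha$ and its transpose have the same kernel.
\end{lemma}

\begin{proof}
The transpose of the signed permutation matrix $c_\pi$ is $c_\pi^{-1}$. If $\pi_0$ is the longest element of $S_\alpha$, then $c_{\pi_0} = c_{\pi_0\pi^{-1}} c_\pi$ for all $\pi \in S_\alpha$, so that $c_\pi^{-1} = c_{\pi_0}^{-1} c_{\pi_0\pi^{-1}}$. Summing over $\pi$ shows that the transpose of $\Omega_\alpha$ is $c_{\pi_0}^{-1}\Omega_\alpha$.
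\end{proof}

\subsection{Removing the signs}\label{sub:Signs}

Let $W$ be a finite real reflection group and let $Q_W$ be its rack of reflections, with $x^y = y^{-1}xy$. We normalize the roots to unit length and write $s_\xi$ for the reflection along the root $\xi$. The space $V_W$ is spanned by symbols $x_\xi = -x_{-\xi}$ and carries the Yang-Baxter operator
\[
c_W \colon x_\xi \otimes x_\eta \mapsto x_\eta \otimes x_{s_\eta(\xi)} .
\]
We denote its Nichols algebra by $\Ni_W$. Up to reversing the order of tensor factors, this is the algebra of \cite{Bazlov}. For $W = S_n$ we recover \eqref{eq:Braiding}. In that case the next lemma, and the use of the double cover in its proof, are due to Vendramin \cite{Ven}.

\begin{lemma}\label{lem:Signs}
The operators $c_W$ and $-c_{Q_W}$ define isomorphic $\Br_m$-modules for every $m$. The algebras $\Ni_W$ and $\Ni(Q_W)$ thus have isomorphic spaces $R_m$.
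\end{lemma}

\begin{proof}
In the Clifford algebra, where $\xi^2 = 1$ for unit vectors, we have $\xi\eta = -\eta \, s_\eta(\xi)$. A product of roots $\xi_1 \cdots \xi_m$ is one of the two lifts of $g = s_{\xi_1} \cdots s_{\xi_m}$ to the Pin group. Choose a lift $\hat g$ for each $g \in W$, write $\xi_1 \cdots \xi_m = \varepsilon \hat g$ with $\varepsilon = \pm 1$, and define
\[
x_{\xi_1} \otimes \dots \otimes x_{\xi_m} \mapsto \varepsilon \, s_{\xi_1} \otimes \dots \otimes s_{\xi_m}.
\]
Both sides change sign when $\xi_i$ is replaced by $-\xi_i$, so this is a well-defined linear isomorphism. Applying $c_W$ in positions $i,i+1$ changes the reflections by $c_{Q_W}$, preserves $g$, and replaces $\varepsilon$ by $-\varepsilon$. The last assertion follows from Remark \ref{rem:Additive}.
\end{proof}

\section{The Hurwitz complex and its behavioural subcomplex}\label{sec:Complex}

In this section and the next we fix a finite rack $Q$ and an integer $m \ge 3$.

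\subsection{Hurwitz spaces}

Let $X \subset \C^m$ be the set of vectors with distinct coordinates and sum zero, so that $\Conf_m = X/S_m$. Our base point is the image of the real vector $v$ with $v_j = j - \frac{m+1}{2}$.

The covering $\Hur_m \to \Conf_m$ has fibre $Q^m$ over the base point. Its monodromy is as follows: the half twist that exchanges the $j$th and $(j+1)$st points, the left one passing below the right one, acts by $c_Q$ in positions $j,j+1$. By Riemann's existence theorem, finite coverings of algebraic varieties and maps between such coverings are algebraic.

\subsection{A cell complex}

For $a \in \R^m$ and $\pi \in S_m$ we write $a^\pi = (a_{\pi(1)},\dots,a_{\pi(m)})$. For a composition $\alpha$ with $k$ blocks, let $P_\alpha$ be the convex hull of the points $v^\pi$ with $\pi \in S_\alpha$. This is a face of dimension $m-k$ of the permutohedron $P = P_{(m)}$. On $P_\alpha$, coordinates from different blocks differ by at least $1$.

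The facets of $P_\alpha$ are the polytopes $P_\beta^\pi$, where $\beta$ arises from $\alpha$ by splitting one block in two and $\pi \in S_\alpha^\beta$. Near $v$ the faces $P_\alpha$ look like the faces of an orthant. We can therefore orient them so that $P_\beta$ occurs in $\partial P_\alpha$ with the sign $[\alpha:\beta] = (-1)^{l-1}$ when the $l$th block is split. The map $a \mapsto a^\pi$ changes the orientation of $P_\alpha$ by $\sgn(\pi)$. Giving $P_\beta^\pi$ the orientation transported from $P_\beta$, we obtain
\begin{equation}\label{eq:Boundary}
\partial P_\alpha = \sum_\beta \, [\alpha:\beta] \sum_{\pi \in S_\alpha^\beta} \sgn(\pi) \, P_\beta^\pi .
\end{equation}

We now push $P$ off the diagonals by adding imaginary parts. With $h(t) = \max(0,1-|t|)$ we define
\[
b_j(a) = \sum_{l=1}^m \sgn(j-l) \, h(a_l - a_j)
\qquad\text{and}\qquad
z(s,a) = a + \sqrt{-1} \, s \, b(a).
\]
The vector $b(a)$ has sum zero and vanishes at the vertices of $P$. Let $D$ be the set of all $(s,a) \in [0,1] \times P$ such that $s > 0$ or $a$ has distinct coordinates. It is contractible, since it retracts by deformation to $\{1\} \times P$.

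\begin{lemma}\label{lem:Cells}
We have $z(D) \subset X$. For $x \in Q^m$ let $e_x \colon D \to \Hur_m$ be the lift of $D \to \Conf_m$ with $e_x(1,v) = x$. Then
\begin{equation}\label{eq:Gluing}
e_x(s,a^\pi) = e_{\tilde\pi x}(s,a)
\end{equation}
holds for $(s,a) \in D$ in each of the following cases:
\begin{enumerate}
\item $a \in P_\beta$, and $\pi^{-1}$ is increasing on each block of $\beta$;
\item $s = 0$ and $a_1 < \dots < a_m$, with $\pi \in S_m$ arbitrary.
\end{enumerate}
\end{lemma}

\begin{proof}
If $i<j$ and $a_i = a_j$, then
\[
b_j(a) - b_i(a) = \sum_l \bigl( \sgn(j-l) - \sgn(i-l) \bigr) \, h(a_l - a_i) \ge 2 .
\]
This proves $z(D) \subset X$. It also shows that strand $i$ lies below strand $j$ whenever their real parts agree.

Along the segment from $v$ to $v^\pi$, strand $i$ moves to position $\pi(i)$, and two real parts meet exactly once for each inversion of $\pi$. For $s=1$ this path is therefore the positive braid of $\pi$. Since $z(s,v^\pi)$ does not depend on $s$, we get $e_x(s,v^\pi) = \tilde\pi x$ for all $s$. This is \eqref{eq:Gluing} for $a = v$.

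In case (1), only those $l$ contribute to $b_j(a^\pi)$ for which $\pi(l)$ and $\pi(j)$ lie in the same block of $\beta$. For these we have $\sgn(j-l) = \sgn(\pi(j)-\pi(l))$. Hence $b(a^\pi) = b(a)^\pi$ and $z(s,a^\pi) = z(s,a)^\pi$. In case (2) the last equation is obvious. In both cases the two sides of \eqref{eq:Gluing} are lifts of the same map on a connected set, and they agree where $a = v$.
\end{proof}

Take one cell $P_\alpha \times \{x\}$ for each $\alpha$ and each $x \in Q^m$, and identify its facet $P_\beta^\pi \times \{x\}$ with $P_\beta \times \{\tilde\pi x\}$. By case (1), the maps $e_x(1,\cdot)$ define a map from this cell complex to $\Hur_m$.

\begin{theorem}[Salvetti \cite{Sal87,Sal94}]\label{thm:Salvetti}
This map is a homotopy equivalence.
\end{theorem}

Salvetti's theorem concerns $\Conf_m$, and it passes to every covering. The particular choice of $b$ is immaterial: the conditions on the imaginary parts are that $b_i < b_j$ whenever $i<j$ and $a_i = a_j$, together with compatibility on faces, and these conditions are convex.

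\begin{definition}
The \emph{Hurwitz complex} $C^*$ is the cellular cochain complex of this cell complex. An element $f \in C^{m-k}$ is a family of linear forms $f(\alpha,\cdot)$ on $V^{\otimes m}$, indexed by the compositions with $k$ blocks. By \eqref{eq:Boundary} the coboundary is
\begin{equation}\label{eq:Coboundary}
(df)(\alpha,x) = \sum_\beta \, [\alpha:\beta] \; f(\beta, \Delta_\alpha^\beta x).
\end{equation}
\end{definition}

The orientation signs in \eqref{eq:Boundary} are the reason why $-c_Q$ appears here, and not $c_Q$.

\subsection{The behavioural subcomplex}

\begin{definition}
A cochain $f$ is \emph{behavioural} if $f(\alpha, u_1 \otimes \dots \otimes u_k)$ depends only on the behavioural equivalence classes of the tensors $u_j \in V^{\otimes\alpha_j}$. This means that $f(\alpha,\cdot)$ vanishes on $\ker\Omega_\alpha$. We denote the space of behavioural cochains by $C_\equiv^*$.
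\end{definition}

Every family $u = (u_\alpha)$ of tensors in $V^{\otimes m}$ defines a behavioural cochain
\[
(\Theta u)(\alpha,x) = \langle u_\alpha, \Omega_\alpha x \rangle ,
\]
and every behavioural cochain is of this form.

\begin{proposition}\label{prop:Relations}
The behavioural cochains form a subcomplex of $C^*$. If $\Theta u \in C_\equiv^{m-2}$ is a cocycle, then $\sum_\alpha u_\alpha \in I_m$, and $[\Theta u] \mapsto [\sum_\alpha u_\alpha]$ is an isomorphism $H^{m-2}(C_\equiv^*) \cong R_m$.
\end{proposition}

\begin{proof}
For a connected graded algebra $A$, let $\BarC(A)$ be the part of degree $m$ of its reduced bar complex. Its $k$th term is the sum of the spaces $A_{\alpha_1} \otimes \dots \otimes A_{\alpha_k}$, and its differential multiplies the factors $l$ and $l+1$ with the sign $(-1)^{l-1}$.

For $A = T$ each of these spaces is $V^{\otimes m}$. Equations \eqref{eq:Factor} and \eqref{eq:Coboundary} give
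\[
(d\Theta u)(\alpha,x) = \sum_\beta \, [\alpha:\beta] \, \langle u_\beta, \Omega_\alpha x \rangle ,
\]
so that $\Theta \colon \BarC_k(T) \to C^{m-k}$ commutes with the differentials. Its image $C_\equiv^*$ is therefore a subcomplex. By Lemma \ref{lem:Transpose} its kernel $J$ is the sum of the spaces $\ker\Omega_\alpha$, whence $C_\equiv^{m-*} \cong \BarC_*(\Ni(Q))$.

The complex $\BarC(T)$ is $V^{\otimes m}$ tensored with the augmented chain complex of a simplex on $m-1$ vertices, hence acyclic. The connecting map $H^{m-2}(C_\equiv^*) \to H_1(J)$ is thus an isomorphism, and it sends $[\Theta u]$ to $[\sum_\alpha u_\alpha]$. Finally,
\[
H_1(J) = I_m \Big/ \sum_{0<k<m} \bigl( I_k \otimes V^{\otimes(m-k)} + V^{\otimes k} \otimes I_{m-k} \bigr) = R_m ,
\]
because $I$ is an ideal.
\end{proof}

\section{Constructing the homotopy}\label{sec:Homotopy}

We shall flatten the cells onto the real line by letting $s$ decrease from $1$ to $0$. At $s=0$ some points collide, so the homotopy leaves the Hurwitz space. For forms of the first kind these collisions make no contribution.

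\subsection{Forms of the first kind}

Let $\Hur_m^{\mathrm{ord}} = \Hur_m \times_{\Conf_m} X$ be the Hurwitz space with ordered points. The action $z \mapsto e^t z$ of $\C$ on $X$ lifts to this covering. Let $q \colon \Hur_m^{\mathrm{ord}} \to U$ be the quotient map.

The function $z_2 - z_1$ yields a splitting $X \cong \C^* \times (X/\C^*)$. It shows that $U$ is a finite covering of the hyperplane complement $X/\C^* \subset \PP^{m-2}$. Hence $U$ is a smooth variety of dimension $m-2$, possibly disconnected, and $q$ is algebraic. We choose a smooth projective compactification $Y \supset U$ whose boundary $Y \smallsetminus U$ is a divisor with normal crossings.

\begin{definition}\label{def:FirstKind}
An $(m-2)$-form $\omega$ on $\Hur_m$ is \emph{of the first kind} if its pull-back to $\Hur_m^{\mathrm{ord}}$ equals $q^*\omega_Y$ for some holomorphic $(m-2)$-form $\omega_Y$ on $Y$.
\end{definition}

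Holomorphic forms are birational invariants, so the choice of $Y$ plays no role. The form $\omega_Y$ is holomorphic of top degree, so that $\omega_Y$ and $\omega$ are closed.

\begin{lemma}\label{lem:NonZero}
A non-zero form of the first kind has a non-zero class in $H^{m-2}(\Hur_m;\C)$.
\end{lemma}

\begin{proof}
The map $q$ restricts to a finite covering of $U$ on the slice $z_2 - z_1 = 1$. Finite coverings induce injections in complex cohomology. Thus, if $\omega$ is exact, then so is $\omega_Y|_U$. By Deligne \cite[3.2.13]{Del}, the holomorphic forms on $Y$, and even those with logarithmic poles along the boundary, inject into $H^*(U;\C)$. Hence $\omega_Y = 0$.
\end{proof}

\subsection{Stokes' formula with collisions}

We use the standard facts that a smooth form is absolutely integrable over a compact semialgebraic chain and that Stokes' formula holds for such chains \cite{Her,OS}.

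\begin{lemma}\label{lem:Stokes}
Let $K$ be an oriented compact polytope of dimension $m-1$, and let $N \subset \partial K$ be a closed semialgebraic set of dimension at most $m-3$. Let $g \colon K \smallsetminus N \to U$ be continuous and semialgebraic. Suppose that all limit values of $g$ at points of $N$ lie in $Y \smallsetminus U$. Then $g^*\omega_Y$ is absolutely integrable on each facet of $K$, and $\int_{\partial K} g^*\omega_Y = 0$.
\end{lemma}

\begin{proof}
The closure $\Gamma \subset K \times Y$ of the graph of $g$ is compact and semialgebraic. Its part $\Gamma_N$ over $N$ is the frontier of the graph. It therefore has dimension at most $m-2$, and by hypothesis it projects into $Y \smallsetminus U$.

Triangulate $\Gamma$ compatibly with $\Gamma_N$ and with the preimages of the facets of $K$. The $(m-1)$-simplices, oriented by $K$, form a chain. Its boundary is the graph of $g$ over $\partial K \smallsetminus N$, plus a chain supported in $\Gamma_N$. The set $Y \smallsetminus U$ is a finite union of complex manifolds of dimension less than $m-2$, on each of which $\omega_Y$ restricts to zero. The chain in $\Gamma_N$ thus contributes nothing, and the claim follows from Stokes' formula and $d\omega_Y = 0$.
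\end{proof}

\subsection{Flattening the cells}

Let $\omega$ be of the first kind. For compositions $\alpha$ with two blocks and $\beta$ with three blocks we put
\[
f_s(\alpha,x) = \int_{P_\alpha} e_x(s,\cdot)^*\omega \quad (s = 0,1),
\qquad
t(\beta,x) = \int_{[0,1] \times P_\beta} e_x^*\omega .
\]
We also set $\Sigma_\alpha = \{ a \in P_\alpha \mid a_1 < \dots < a_m \}$ and
\[
u_\alpha = \sum_{x \in Q^m} \Bigl( \int_{\Sigma_\alpha} e_x(0,\cdot)^*\omega \Bigr) \, x \;\in V^{\otimes m}.
\]

\begin{theorem}\label{thm:Homotopy}
These integrals converge absolutely, and we have
\[
f_1 - f_0 = dt \qquad\text{and}\qquad f_0 = \Theta u .
\]
The cocycle $f_1$ defined by $\omega$ is thus cohomologous to a behavioural cocycle.
\end{theorem}

\begin{proof}
Fix $x \in Q^m$ and a composition $\alpha$ with two blocks. Put $K = [0,1] \times P_\alpha$ and $N = K \smallsetminus D$. The set $N$ consists of the points $(0,a)$ where $a$ has two equal coordinates, so its dimension is at most $m-3$.

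The pair $(e_x,z)$ maps $K \smallsetminus N$ to $\Hur_m^{\mathrm{ord}}$. It is semialgebraic, being a continuous lift of the semialgebraic map $z$ through a finite algebraic covering. Let $g$ be its composition with $q$, so that $g^*\omega_Y = e_x^*\omega$.

Because $\alpha$ has two blocks, every $a \in P_\alpha$ is non-zero. The map $(s,a) \mapsto [z(s,a)] \in \PP^{m-2}$ is therefore continuous on all of $K$, and it sends $N$ to the complement of $X/\C^*$. Consequently $g$ has no limit value in $U$ at a point of $N$.

Lemma \ref{lem:Stokes} now gives convergence, together with the equation
\[
f_1(\alpha,x) - f_0(\alpha,x) = \int_{[0,1] \times \partial P_\alpha} e_x^*\omega .
\]
By \eqref{eq:Boundary} and case (1) of Lemma \ref{lem:Cells}, the right-hand side equals
\[
\sum_\beta \, [\alpha:\beta] \sum_{\pi \in S_\alpha^\beta} \sgn(\pi) \, t(\beta,\tilde\pi x) = (dt)(\alpha,x).
\]

It remains to compute $f_0$. Up to a set of measure zero, $P_\alpha$ is the disjoint union of the sets $\Sigma_\alpha^\pi$ with $\pi \in S_\alpha$. Case (2) of Lemma \ref{lem:Cells} yields
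\[
f_0(\alpha,x) = \sum_{\pi \in S_\alpha} \sgn(\pi) \int_{\Sigma_\alpha} e_{\tilde\pi x}(0,\cdot)^*\omega
= \langle u_\alpha, \Omega_\alpha x \rangle . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Periods}]
The facets of $P$ that meet the chamber $a_1 < \dots < a_m$ are exactly the $P_\alpha$ with two blocks, and they are oriented as parts of $\partial P$. Each ray in the chamber meets $\partial P$ once. The union of the sets $\Sigma_\alpha$ is thus a copy of the simplex $\Sigma$, which we orient accordingly, and $e_x(0,\cdot)$ maps it to $\Sigma_x$. It follows that $\sum_\alpha u_\alpha = w(\omega)$.

By Theorem \ref{thm:Homotopy} the cochain $\Theta u$ is a cocycle, so $w(\omega) \in I_m$ by Proposition \ref{prop:Relations}. Suppose that $w(\omega)$ vanishes in $R_m$. The same proposition shows that $\Theta u$ is a coboundary in $C_\equiv^*$, hence also in $C^*$. Then $f_1$ is a coboundary, and $\omega$ is exact by Theorem \ref{thm:Salvetti}. Lemma \ref{lem:NonZero} gives $\omega = 0$.
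\end{proof}

\section{From curves of genus ten to relations}\label{sec:GenusTen}

We now construct a non-zero form of the first kind for $39$ transpositions in $S_{11}$. Up to scaling this Hurwitz space has dimension $37$, which is also the dimension of the moduli space of curves of genus $10$ with $10$ marked points.

\subsection{A canonical form}

Let $\Mbar_{g,n}$ be the smooth proper stack of stable $n$-pointed curves of genus $g$. We write $\lambda$ for the Hodge class and $\psi$ for the sum of the cotangent classes at the marked points. The boundary class $\delta$ is the sum of $\delta_{\mathrm{irr}}$ and the classes $\delta_{i,S}$, the latter parametrizing curves with a separating node that cuts off genus $i \le g/2$ and the markings $S$. We use three known results.

\begin{enumerate}
\item[(A)] The canonical class of $\Mbar_{g,n}$ is $13\lambda + \psi - 2\delta$, see \cite[Chapter XIII, \S7]{ACG}.
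\item[(B)] For $g \ge 3$ the Picard group of $\Mbar_{g,n}$ is free abelian \cite{AC}. Equalities between integral divisor classes can thus be checked over the rationals.
\item[(C)] The curves of genus $10$ that lie on a K3 surface have as closure an irreducible divisor in $\Mbar_{10}$. Its class is
\[
7\lambda - \delta_{\mathrm{irr}} - \sum_{i=1}^5 k_i \, \delta_i ,
\qquad (k_1,k_2,k_3,k_4) = (5,9,12,14), \quad k_5 \ge 6 .
\]
This is due to Farkas--Popa \cite[Theorem 1.6]{FP}; the coefficient of $\lambda$ was found by Cukierman--Ulmer \cite{CU}.
\end{enumerate}

The following consequence is known, compare \cite{FP,BM}. We include the proof because we need a section of the canonical bundle itself, and not merely of one of its powers.

\begin{proposition}\label{prop:Canonical}
The stack $\Mbar_{10,10}$ carries a non-zero holomorphic $37$-form $\kappa$.
\end{proposition}

\begin{proof}
Evaluating regular differentials at the marked points defines a map from the Hodge bundle, of rank $10$, to the sum of the ten cotangent lines. Its determinant, considered by Logan \cite{Logan}, is a section of the class $\psi - \lambda$. It is not identically zero, because no non-zero differential vanishes at ten general points of a curve of genus $10$.

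On a general curve of $\delta_{0,S}$, every regular differential vanishes identically on the rational component. Hence $|S|$ rows of the matrix vanish along $\delta_{0,S}$, where $|S| \ge 2$ by stability. The class
\[
L = \psi - \lambda - \sum_S |S| \, \delta_{0,S}
\]
is therefore effective. Let $F$ be the pull-back of the divisor in (C). Then
\[
13\lambda + \psi - 2\delta
= 2F + L + \sum_S (|S|-2) \, \delta_{0,S} + \sum_{i \ge 1,\,S} (2k_i - 2) \, \delta_{i,S},
\]
where each boundary divisor is counted once. The right-hand side is a sum of effective divisors with non-negative integer coefficients. We conclude by (A) and (B).
\end{proof}

\subsection{Coverings of degree eleven}

Let $Q$ be the rack of transpositions in $S_{11}$ and let $m = 39$. Let $O \subset Q^{39}$ be the set of words whose letters generate $S_{11}$ and have product $(10\;11)$. This set is stable under the braid group. It defines unions of components $\Hur_O \subset \Hur_{39}$ and $U_O \subset U$.

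\begin{proposition}\label{prop:Form}
There is a non-zero form of the first kind on $\Hur_{39}$ that is supported on $\Hur_O$.
\end{proposition}

\begin{proof}
We use the classical interpretation of Hurwitz spaces, see \cite{Ful,ETW}. A point of $\Hur_O$ is a connected covering $\phi \colon C \to \PP^1$ of degree $11$, simply branched over the given $39$ points of $\C$, together with a numbering of the sheets over a distant half-plane. These coverings form an algebraic family.

The monodromy at $\infty$ is $(10\;11)$. There are thus $40$ simple branch points in all, and $C$ has genus $10$ by the Riemann-Hurwitz formula. The polar divisor is
\[
\phi^*(\infty) = p_1 + \dots + p_9 + 2p_{10},
\]
where $p_j$ lies on the $j$th sheet. The pointed curve $(C;p_1,\dots,p_{10})$ does not change when $\phi$ is scaled. We thus obtain a morphism $\mu$ from $U_O$ to the coarse moduli space $M_{10,10}$. Both spaces have dimension $37$.

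\medskip
\textit{First step: some component of $U_O$ dominates $M_{10,10}$.}
Consider the open subset of $U_O$ where $\phi^*(\infty)$ is non-special. There $h^0(\phi^*(\infty)) = 2$, so the pointed curve determines $\phi$ up to an affine transformation, and $\mu$ has finite fibres. It suffices to show that this subset is non-empty.

Fix a smooth curve $C$ of genus $10$, with canonical divisor $K_C$. Writing $p,p'$ for points and $E_j$ for effective divisors of degree $j$, consider the divisor classes of degree $11$ of the forms
\[
K_C - E_7, \qquad K_C + p - E_8, \qquad 3p + E_8, \qquad 2p + 2p' + E_7 .
\]
Each of these families depends on at most $9$ parameters, whereas $\operatorname{Pic}^{11}(C)$ has dimension $10$. Choose a class outside all four.

By Riemann-Roch, avoiding the first two families means that the class is non-special and has no base point. It therefore defines a map $\phi \colon C \to \PP^1$ of degree $11$. Avoiding the last two means that $\phi$ is simply branched. We move one of its $40$ branch points to $\infty$, translate the others to have sum zero, and number the sheets suitably. The monodromy group is transitive and generated by transpositions, hence equal to $S_{11}$. This gives the required point of $U_O$.

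\medskip
\textit{Second step: the form $\kappa$ pulls back to a holomorphic form on $Y$.}
A general pointed curve has no automorphisms, so the stack and its coarse space agree on a dense open set. On each dominating component, $\mu^*\kappa$ is therefore a non-zero rational $37$-form. Let $\omega_Y$ be this form on the corresponding components of $Y$, and zero on all others.

Consider a prime divisor of $Y$, with local equation $y$, and let $r$ be the order of $\omega_Y$ along it. Since $\Mbar_{10,10}$ is proper, the rational map from $Y$ to this stack extends over the generic point of the divisor after a finite extension, of ramification index $e \ge 1$, say. After this extension the form is regular. The substitution $y = \tilde y^{\,e}$ shows that its order is then $er + e - 1$. Hence $er + e - 1 \ge 0$, which forces $r \ge 0$. Thus $\omega_Y$ is holomorphic.

\medskip
Finally, $\mu$ does not depend on the ordering of the branch points. The form $q^*\omega_Y$ is therefore invariant under the free action of $S_{39}$ on $\Hur_{39}^{\mathrm{ord}}$. It descends to the desired form on $\Hur_{39}$.
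\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Let $\omega$ be the form of Proposition \ref{prop:Form}. The tensor $w(\omega)$ is supported on $O$, and it is non-zero in $R_{39}$ by Theorem \ref{thm:Periods}. Hence $R(O) \ne 0$.

Now let $Q$ be the rack of transpositions in $S_n$, where $n \ge 11$. Each choice of $11$ of the $n$ symbols, and of one of the $55$ transpositions among them, gives a $\Br_{39}$-stable subset of $Q^{39}$ isomorphic to $O$. These subsets are disjoint. By Remark \ref{rem:Additive} we obtain $\dim R_{39} \ge 55\binom{n}{11}$ for $\Ni(Q)$. By Lemma \ref{lem:Signs} the same holds for $\Ni_n$.

In degree $39$, the ideal generated by the relations \eqref{eq:FK} is contained in $V_n \otimes I_{38} + I_{38} \otimes V_n$. Over $\C$ the kernel of $\FK_n \to \Ni_n$ in this degree thus maps onto $R_{39}$.

Let $\K$ be an arbitrary field. In each degree, $\FK_n$ is the cokernel of an integer matrix, whereas $\Ni_n$ is isomorphic to the image of the integer matrix $\Omega_m$. The rank of an integer matrix over $\K$ is at most its rank over $\C$. On passing from $\C$ to $\K$, the dimension of $\FK_n$ in degree $39$ cannot decrease, and that of $\Ni_n$ cannot increase. The bound on the kernel follows.
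\end{proof}

\section{Examples and applications}\label{sec:Examples}

\begin{example}[trivial rack]\label{exm:Trivial}
If $Q$ has one element, then $\Ni(Q) = \C[x]/(x^2)$ and $\Hur_m = \Conf_m$. The variety $Y$ is rational, so there are no non-zero forms of the first kind, in agreement with the absence of higher relations. The complex $C_\equiv^*$ is concentrated in degree $0$, whereas $H^1(\Conf_m;\C) = \C$. Unlike the quasi-diagonal subcomplex of \cite{Eis}, the behavioural subcomplex is therefore not a homotopy retract, and Theorem \ref{thm:Homotopy} does not extend to arbitrary closed forms.
\end{example}

\begin{example}[dihedral racks and modular symbols]
Let $Q = \Z/p$ with $x^y = 2y - x$, where $p$ is an odd prime, and let $m = 3$. The braid group preserves $x_1 - x_2 + x_3$ and acts on $(x_1 - x_2, x_2 - x_3)$ through $\mathrm{SL}_2(\Z)$. Each orbit of non-constant words thus gives a component of $\Hur_3$ that parametrizes elliptic curves $y^2 = (z-z_1)(z-z_2)(z-z_3)$ with a point of order $p$.

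Every holomorphic differential on the modular curve $X_1(p)$ pulls back to a form of the first kind. Its integrals over the arcs $\Sigma_x$ are its modular symbols in the sense of Manin \cite{Manin}. For $p \ge 11$ the curve $X_1(p)$ has positive genus, and Theorem \ref{thm:Periods} provides minimal cubic relations of $\Ni(Q)$.
\end{example}

Theorem \ref{thm:Main} also settles the other formulations of the conjecture.

\begin{corollary}
For $n \ge 11$ the braided Hopf algebra $\FK_n$ has a non-zero primitive element in some degree between $3$ and $39$. The bilinear form on $\FK_n$ induced by the symmetrizers is degenerate.
\end{corollary}

\begin{proof}
The kernel of $\FK_n \to \Ni_n$ is a graded Hopf ideal that vanishes in degrees at most $2$ and is non-zero in degree $39$. Its lowest non-zero component consists of primitive elements. This kernel is also the radical of the form.
\end{proof}

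\begin{corollary}
Let $W$ be a Weyl group of type $B_n$ or $D_n$ with $n \ge 11$. Then Bazlov's algebra $\Ni_W$ has minimal relations of degree $39$. In particular, it is not quadratic in the simply laced type $D_n$.
\end{corollary}

\begin{proof}
The rack $Q_W$ contains the transpositions of $S_{11}$, so $Q_W^{39}$ contains the stable subset $O$. We conclude by Remark \ref{rem:Additive} and Lemma \ref{lem:Signs}.
\end{proof}

\section{Open questions}\label{sec:Questions}

\subsection{From eleven symbols to six}

Our construction needs a canonical form on a moduli space of curves, and the one provided by the K3 divisor leads to $n = 11$. The space $R_m$ may well be non-zero when there is no form of the first kind.

\begin{question}
Is $\FK_n \to \Ni_n$ bijective for $6 \le n \le 10$? For $n \ge 11$, what is the lowest degree of its kernel?
\end{question}

\subsection{From one relation to a presentation}

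Since $R_{39}$ is defined over the rationals, there are minimal relations of degree $39$ with integer coefficients. Our formula, however, gives periods.

\begin{question}
Can such a relation be described combinatorially? Does it have a meaning in Schubert calculus?
\end{question}

\begin{question}
Is $\Ni_n$ finitely presented?
\end{question}

By Theorem \ref{thm:Periods}, a positive answer for a given $n$ would imply that the Hurwitz spaces of $n$-sheeted coverings carry no non-zero form of the first kind once the number of branch points is large.

\begin{thebibliography}{99}

\bibitem{AAHLRV} N.~Andruskiewitsch, I.~Angiono, I.~Heckenberger, S.~Lentner, C.~Reiher, L.~Vendramin, \emph{Higher Fomin--Kirillov algebras are infinite-dimensional}, arXiv:2610.10144.

\bibitem{AC} E.~Arbarello, M.~Cornalba, \emph{The Picard groups of the moduli spaces of curves}, Topology \textbf{26} (1987).

\bibitem{ACG} E.~Arbarello, M.~Cornalba, P.~Griffiths, \emph{Geometry of algebraic curves, II}, Springer, 2011.

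\bibitem{BM} I.~Barros, S.~Mullane, \emph{Two moduli spaces of Calabi--Yau type}, Int. Math. Res. Not. (2021).

\bibitem{Bazlov} Y.~Bazlov, \emph{Nichols--Woronowicz algebra model for Schubert calculus on Coxeter groups}, J. Algebra \textbf{297} (2006).

\bibitem{BLM} J.~Blasiak, R.~I.~Liu, K.~M\'esz\'aros, \emph{Subalgebras of the Fomin--Kirillov algebra}, J. Algebraic Combin. \textbf{44} (2016).

\bibitem{CER} G.~Carnovale, F.~Esposito, L.~Rubio y Degrassi, \emph{Truncated factorized perverse sheaves on $\mathrm{Sym}(\C)$}, arXiv:2502.21213.

\bibitem{CU} F.~Cukierman, D.~Ulmer, \emph{Curves of genus ten on K3 surfaces}, Compositio Math. \textbf{89} (1993).

\bibitem{Del} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem{Eis} M.~Eisermann, \emph{Yang-Baxter deformations and rack cohomology}, Trans. Amer. Math. Soc. \textbf{366} (2014); arXiv:0808.0108.

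\bibitem{ETW} J.~Ellenberg, T.~Tran, C.~Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem{FP} G.~Farkas, M.~Popa, \emph{Effective divisors on $\Mbar_g$, curves on K3 surfaces, and the slope conjecture}, J. Algebraic Geom. \textbf{14} (2005).

\bibitem{FK} S.~Fomin, A.~N.~Kirillov, \emph{Quadratic algebras, Dunkl elements, and Schubert calculus}, Advances in geometry, Progr. Math. \textbf{172}, Birkh\"auser, 1999.

\bibitem{FoP} S.~Fomin, C.~Procesi, \emph{Fibered quadratic Hopf algebras related to Schubert calculus}, J. Algebra \textbf{230} (2000).

\bibitem{Ful} W.~Fulton, \emph{Hurwitz schemes and irreducibility of moduli of algebraic curves}, Ann. of Math. \textbf{90} (1969).

\bibitem{GHV} M.~Gra\~na, I.~Heckenberger, L.~Vendramin, \emph{Nichols algebras of group type with many quadratic relations}, Adv. Math. \textbf{227} (2011).

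\bibitem{Her} M.~Herrera, \emph{Integration on a semianalytic set}, Bull. Soc. Math. France \textbf{94} (1966).

\bibitem{KS} M.~Kapranov, V.~Schechtman, \emph{Shuffle algebras and perverse sheaves}, Pure Appl. Math. Q. \textbf{16} (2020); arXiv:1904.09325.

\bibitem{Logan} A.~Logan, \emph{The Kodaira dimension of moduli spaces of curves with marked points}, Amer. J. Math. \textbf{125} (2003).

\bibitem{Ma} Z.~Y.~Ma, \emph{Weight filtration of Hurwitz spaces and quantum shuffle algebras}, arXiv:2601.03871.

\bibitem{Majid} S.~Majid, \emph{Noncommutative differentials and Yang-Mills on permutation groups $S_N$}, Hopf algebras in noncommutative geometry and physics, Dekker, 2005.

\bibitem{Manin} Yu.~I.~Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972).

\bibitem{MS} A.~Milinski, H.-J.~Schneider, \emph{Pointed indecomposable Hopf algebras over Coxeter groups}, Contemp. Math. \textbf{267} (2000).

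\bibitem{OS} T.~Ohmoto, M.~Shiota, \emph{$C^1$-triangulations of semialgebraic sets}, J. Topol. \textbf{10} (2017).

\bibitem{Sal87} M.~Salvetti, \emph{Topology of the complement of real hyperplanes in $\C^N$}, Invent. Math. \textbf{88} (1987).

\bibitem{Sal94} M.~Salvetti, \emph{The homotopy type of Artin groups}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{SV} V.~Schechtman, A.~Varchenko, \emph{Quantum groups and homology of local systems}, Algebraic geometry and analytic geometry (Tokyo, 1990), Springer, 1991.

\bibitem{Ven} L.~Vendramin, \emph{Nichols algebras associated to the transpositions of the symmetric group are twist-equivalent}, Proc. Amer. Math. Soc. \textbf{140} (2012).

\end{thebibliography}

\end{document}
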